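\documentclass[a4paper]{article}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proofbold}[1]{\paragraph{Proof of #1.}}{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{On the extremal problem behind the Selberg sieve:\\ prime tuples are not the densest sifted sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many integers of $[1,y]$ can remain after $k$ residue classes are removed modulo every prime. Selberg's sieve shows that the answer is at most about $2^kk!$ times the expected number of prime $k$-tuples up to $y$, and the prime $k$-tuples are the natural candidates for the maximum.

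We prove that for every $k\geq2$ they fall short of it by a constant factor. This factor is at least $8\pi^{-3/2}e^{-\gamma/2}=1.0765\ldots$ when $k=2$, and at least $(k+1)^{-3/5}(4/\pi)^k$ in general. The construction rests on coverings of a finite abelian group by proper subgroups.

As an application, the prime tuples conjecture forces the constant in the uniform Brun--Titchmarsh inequality for prime $k$-tuples to exceed $1$ for all $k\geq 2$ and to grow exponentially with $k$. We also enlarge, unconditionally, Maier's upward oscillations of the primes: infinitely many intervals $(x,x+\log^2x]$ contain more than $1.064\log x$ primes.
\end{abstract}

\section{Notation and basic definitions}

The letter $p$ is reserved for primes, $\gamma$ is Euler's constant and $P(z)=\prod_{p\leq z}p$. We put $G_q=(\Z/q\Z)^\times$. If $H$ is a subgroup of $G_q$ and $n$ is an integer, then $n\in H$ means that $(n,q)=1$ and that the class of $n$ lies in $H$. The \emph{density} of a subgroup is the reciprocal of its index.

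A \emph{profile} is a bounded, integer-valued function $\nu$ on the primes with $0\leq\nu(p)<p$. We write $V_\nu(z)=\prod_{p\leq z}(1-\nu(p)/p)$ and
\[
S_\nu(y,z)=\max\ \#\{1\leq n\leq y:\ n\bmod p\notin\Omega_p\text{ for all }p\leq z\},
\]
the maximum being taken over all choices of sets $\Omega_p\subset\Z/p\Z$ with $|\Omega_p|=\nu(p)$.

For a set $\cH$ of $k$ integers, $\nu_\cH(p)$ is the number of classes modulo $p$ that it occupies. The set is \emph{admissible} if $\nu_\cH(p)<p$ for all $p$, and in that case we define
\[
\fS(\cH)=\prod_p\Big(1-\frac{\nu_\cH(p)}{p}\Big)\Big(1-\frac1p\Big)^{-k},\qquad \rho_\cH(y)=S_{\nu_\cH}(y,y).
\]
The \emph{prime tuples conjecture} asserts that every admissible set has infinitely many translates consisting of primes. Finally, for $0<\delta<1$ and $u\geq1$, we set
\begin{equation}\label{defg}
g(\delta,u)=\frac{(e^\gamma/u)^{1-\delta}}{\Gamma(1+\delta)}.
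\end{equation}

\section{Introduction}

A sieve proof of the Brun--Titchmarsh inequality bounds the quantity $\rho^*(y)=\rho_{\{0\}}(y)$, which is the size of the largest admissible subset of $[1,y]$. The inequality $\pi(x+y)-\pi(x)\leq 2y/\log y$ is due to Montgomery and Vaughan \cite{MV73}. Its secondary term has since been refined, notably by Ramar\'e and Schlage-Puchta \cite{RS}, and Zuniga Alterman \cite{ZA} obtained an explicit version from the Barban--Vehov weights. For an admissible set $\cH$ of $k$ integers, Selberg's sieve gives (see \cite[Ch.~5]{HR})
\begin{equation}\label{selberg}
\rho_\cH(y)\leq\big(2^kk!+o(1)\big)\,\fS(\cH)\frac{y}{\log^ky}.
\end{equation}

The underlying question is what the true constant in \eqref{selberg} is. The integers $n\leq y$ such that $n+h$ is prime for all $h\in\cH$ form a sifted set of the required kind, once the small ones are discarded. According to Hardy and Littlewood they yield the constant $1$. Hensley and Richards \cite{HeRi} showed that $\rho^*(y)\geq\pi(y)+(\log2-o(1))y/\log^2y$, so the primes are not exactly extremal. Their gain is of lower order, however, and the usual expectation is that $\rho^*(y)\sim\pi(y)$; see \cite{Polymath}. Granville \cite{Gr22} proved that Siegel zeros would make the linear sieve sharp on intervals, but these zeros have now been ruled out \cite{OAI,Gr26}. We know of no earlier construction, in any dimension $k$, that yields a constant larger than $1$.

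Our main result gives one in every dimension except the first. It is proved in \S\ref{conclusion}, where the constants $C_k$ are defined.

\begin{maintheorem}\label{main}
Let $k\geq2$ and let $\cH$ be an admissible set of $k$ integers. Then, as $y\to\infty$,
\[
\rho_\cH(y)\geq\big(C_k+o(1)\big)\,\fS(\cH)\frac{y}{\log^ky},
\]
where $C_k>1$ depends only on $k$. Moreover,
\[
C_2\geq\frac{8e^{-\gamma/2}}{\pi^{3/2}}=1.0765\ldots\qquad\text{and}\qquad
\frac{1}{(k+1)^{3/5}}\Big(\frac4\pi\Big)^k\leq C_k\leq\Big(\frac4\pi\Big)^k .
\]
\end{maintheorem}

For instance, some subset of $[1,y]$ misses a class modulo $2$ and two classes modulo every odd prime, and is still $7\%$ larger than the conjectured number of twin primes up to $y$.

The idea is as follows. An integer in a subgroup $H\subset G_q$ cannot have exactly one prime factor outside $H$. Because of this, sifting such integers by the primes outside $H$ leaves more of them than independence would predict. For $H$ of index $2$, this is the classical extremal example of the half-dimensional sieve, due to Selberg and Iwaniec (see \cite{Iw}), which Maynard \cite{May} applied to sums of two squares in short intervals. It gains a factor $2e^{\gamma/2}/\sqrt\pi=1.505\ldots$ and uses only half of the primes, whereas the sieve of Eratosthenes gains $e^\gamma=1.781\ldots$ and uses all of them. By Hall's inequality \cite{Hall}, removing the class $0$ modulo a set of primes never gains more than $e^\gamma$. Our contribution is to superpose several of the cheaper sieves, with independent random translates, in such a way that no prime is used more than $k$ times. When $k=2$, three of them fit, because the Klein group is the union of three proper subgroups, and $(1.505\ldots)^3>(1.781\ldots)^2$.

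The bound \eqref{selberg} is applied to prime tuples because it is uniform in both the interval and the shifts. Theorem \ref{main} limits what can be true with that uniformity.

\begin{maintheorem}[\textbf{Brun--Titchmarsh constant for tuples}]\label{BT}
Let $k\geq2$, let $\varepsilon>0$ and let $y$ be large in terms of $k$ and $\varepsilon$. Then there is an admissible set $\cH$ of $k$ integers such that, for infinitely many $x$, at least
\[
(C_k-\varepsilon)\,\fS(\cH)\frac{y}{\log^ky}
\]
integers $n\in(x,x+y]$ have $\prod_{h\in\cH}(n+h)$ coprime to $P(y)$. If the prime tuples conjecture holds, then the same is true with the stronger requirement that $n+h$ be prime for all $h\in\cH$.
\end{maintheorem}

With one class per prime, the construction still does better than the sieve of Eratosthenes when one sifts up to $y^{1/u}$, for any $1<u\leq2$. This has an unconditional consequence for the primes.

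\begin{maintheorem}\label{maier}
For every $u>1$,
\[
\limsup_{x\to\infty}\frac{\pi(x+\log^ux)-\pi(x)}{\log^{u-1}x}\geq\sup_{\ell\geq2}\,g\Big(\frac1\ell,u\Big)>\frac{e^\gamma}{u},
\]
where $\ell$ runs over the integers. For $u=2$, the upper limit is at least $\sqrt{2e^\gamma/\pi}=1.0648\ldots$.
\end{maintheorem}

The argument of Maier \cite{Maier} gives $e^\gamma\max_{v\geq u}\omega(v)$, where $\omega$ is Buchstab's function. This equals $e^\gamma/u$ for $u\leq1.76$ and $1.010\ldots$ for $u=2$. Maier and Stewart \cite{MS} combined several sieves in order to strengthen the downward oscillations. For $u=2$, the best earlier lower bound that we know of is the value $1.015\ldots$ recorded by Granville and Lumley \cite{GL}.

Two limitations should be stated. First, we do not decide whether $\rho^*(y)\sim\pi(y)$, nor do we lower the constant $2$ in the classical inequality. Our method gives exactly $C_1=1$, because no group is the union of two proper subgroups. Second, the set $\cH$ in Theorem \ref{BT} depends on $y$, so that theorem says nothing about a fixed pattern such as $\{0,2\}$.

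\section{Bounds on integers with prime factors in a subgroup}\label{bounds}

In this section, $Q\geq1$ and a proper subgroup $K\subset G_Q$ of density $\delta$ are fixed. Let $\cB_K$ be the set of positive integers all of whose prime factors belong to $K$, and let $B_K(X)$ be its counting function. Every element of $\cB_K$ belongs to $K$. Put
\[
\Pi_K(X)=\prod_{\substack{p\leq X\\ p\nmid Q,\ p\notin K}}\Big(1-\frac1p\Big).
\]
By Mertens' theorem for arithmetic progressions, there is a constant $c_K>0$ such that
\begin{equation}\label{mertens}
\Pi_K(X)\sim c_K(\log X)^{\delta-1}.
\end{equation}

We need two further classical results. The first is a case of Wirsing's theorem \cite{Wi}: if $f$ is multiplicative, $0\leq f\leq1$ and $\sum_{p\leq X}f(p)\sim\delta X/\log X$ with $\delta>0$, then
\begin{equation}\label{wirsing}
\sum_{n\leq X}f(n)\sim\frac{e^{-\gamma\delta}}{\Gamma(\delta)}\frac{X}{\log X}\prod_{p\leq X}\Big(1+\frac{f(p)}{p}+\frac{f(p^2)}{p^2}+\cdots\Big).
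\end{equation}
The second follows from Selberg's sieve \cite[Thm.~3.6]{MV07}: for all real $t_0$, all $T\geq2$ and all integers $R\geq1$,
\begin{equation}\label{upper}
\#\{t_0<t\leq t_0+T:\ (t,R)=1\}\ll T\prod_{\substack{p\mid R\\ p\leq\sqrt T}}\Big(1-\frac1p\Big),
\end{equation}
with an absolute implied constant.

\begin{lemma}\label{count}
As $X\to\infty$, we have $\displaystyle B_K(X)\sim g(\delta,1)\,\frac{|K|}{Q}\,X\,\Pi_K(X)$.
\end{lemma}

\begin{proof}
Apply \eqref{wirsing} to the indicator function of $\cB_K$. By Mertens' theorem,
\[
\frac{e^{-\gamma}}{\log X}\sim\prod_{p\leq X}\Big(1-\frac1p\Big)=\frac{\varphi(Q)}{Q}\,\Pi_K(X)\prod_{\substack{p\leq X\\ p\in K}}\Big(1-\frac1p\Big)
\]
for $X\geq Q$. Hence
\[
B_K(X)\sim \frac{e^{\gamma(1-\delta)}}{\Gamma(\delta)}\,\frac{\varphi(Q)}{Q}\,X\,\Pi_K(X).
\]
It remains to use $|K|=\delta\varphi(Q)$ and $\Gamma(1+\delta)=\delta\,\Gamma(\delta)$.
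\end{proof}

For integers $1\leq n\leq Y$, let $I_n=(Qn,\,Qn+QY]$. This interval contains exactly $|K|Y$ integers that belong to $K$.

\begin{lemma}\label{window}
Let $u\geq1$, and let $Y,z\to\infty$ with $\log Y/\log z\to u$. Then, uniformly for $1\leq n\leq Y$,
\[
\frac{|\cB_K\cap I_n|}{|K|Y}\sim g(\delta,1)\,\Pi_K(Y)\sim g(\delta,u)\,\Pi_K(z).
\]
\end{lemma}

\begin{proof}
Uniformly for $0\leq X\leq2QY$, we have
\[
B_K(X)=g(\delta,1)\frac{|K|}{Q}X\,\Pi_K(Y)+o\big(Y\Pi_K(Y)\big).
\]
For $X\geq Y/\log^2Y$, this follows from Lemma \ref{count} and \eqref{mertens}. For smaller $X$, both $B_K(X)$ and the main term are $O(Y/\log^2Y)$, which is $o(Y\Pi_K(Y))$. Subtracting the values at the two ends of $I_n$ gives the first relation. The second holds because $\Pi_K(Y)/\Pi_K(z)\to u^{\delta-1}$, by \eqref{mertens}.
\end{proof}

We also need to know that $\cB_K$ does not concentrate in a residue class. It matters that the constant below does not depend on $Q$.

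\begin{lemma}\label{spread}
There is an absolute constant $c_0$ with the following property. If $Y$ is large in terms of $Q$ and $K$, then for all $1\leq n\leq Y$, all primes $p\leq Y$ not dividing $Q$ and all integers $a$,
\[
\#\{l\in\cB_K\cap I_n:\ l\equiv a\ (\mathrm{mod}\ p)\}\leq\frac{c_0}{\sqrt p}\,|\cB_K\cap I_n|.
\]
\end{lemma}

\begin{proof}
Since $\Gamma(1+\delta)\leq1$, we have $g(\delta,1)\geq1$. Thus Lemma \ref{window} gives, for large $Y$,
\begin{equation}\label{lowerB}
|\cB_K\cap I_n|\geq\tfrac12|K|\,Y\,\Pi_K(Y).
\end{equation}
The integers to be counted lie in $|K|$ classes modulo $Qp$. In each class they have the form $l=l_0+Qpt$, where $t$ runs over an interval of length $Y/p$.

Suppose that $p\leq\sqrt Y$. Let $R$ be the product of the primes $p'\leq Y^{1/4}$ with $p'\nmid Qp$ and $p'\notin K$. If $l\in\cB_K$, then $(l,R)=1$. This is equivalent to $(t+t_1,R)=1$, where $Qpt_1\equiv l_0\pmod R$. By \eqref{upper}, each class contributes
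\[
\ll\frac Yp\prod_{p'\mid R}\Big(1-\frac1{p'}\Big)\leq\frac{2Y}{p}\,\Pi_K(Y^{1/4})\leq\frac{10Y}{p}\,\Pi_K(Y),
\]
where the last step uses \eqref{mertens} and holds for large $Y$. Together with \eqref{lowerB}, this proves the bound, even with $p$ in place of $\sqrt p$.

Suppose now that $\sqrt Y<p\leq Y$. Each class contains at most $2Y/p$ integers of $I_n$. By \eqref{lowerB}, the proportion to be bounded is at most $4/(p\,\Pi_K(Y))$. For large $Y$, this is less than $1/\sqrt p$ by \eqref{mertens}.
\end{proof}

\section{A superposition of sieves}\label{superposition}

All three theorems come from the following estimate.

\begin{proposition}\label{key}
Let $H_1,\ldots,H_m$ be proper subgroups of $G_q$, not necessarily distinct, with densities $\delta_1,\ldots,\delta_m$. For $p\nmid q$, put
\[
d(p)=\#\{1\leq j\leq m:\ p\notin H_j\}.
\]
Let $\nu$ be a profile with $\nu(p)\geq d(p)$ for all large $p$. Let $u\geq1$, and let $y,z\to\infty$ with $z\leq y$ and $\log y/\log z\to u$. Then
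\[
S_\nu(y,z)\geq\bigg(\prod_{j=1}^mg(\delta_j,u)+o(1)\bigg)\,y\,V_\nu(z).
\]
\end{proposition}

We choose the classes at random in \S\ref{choice}, and we estimate the probability that a given integer remains in \S\ref{survival}. Completing a sieve by averaging over the remaining classes is a standard device, familiar from the Erd\H{o}s--Rankin method.

\subsection{The choice of the residue classes}\label{choice}

Put $Y=\lfloor y\rfloor$. Since only the primes up to $z$ matter, we may assume that $z\leq Y$. Fix an integer $w\geq\max(q,2m)$ so large that $\nu(p)\geq d(p)$ for all $p>w$. Let $Q=qP(w)$, so that $p\nmid Q$ if and only if $p>w$. Let $K_j$ be the inverse image of $H_j$ under the reduction map $G_Q\to G_q$. This map is onto, so $K_j$ has density $\delta_j$. For $p>w$, we have $p\in K_j$ if and only if $p\in H_j$. Therefore
\begin{equation}\label{prodPi}
\prod_{j=1}^m\Pi_{K_j}(z)=\prod_{w<p\leq z}\Big(1-\frac1p\Big)^{d(p)}.
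\end{equation}

Choose $b_1,\ldots,b_m$ independently, with $b_j$ uniformly distributed over the integers of $(0,QY]$ that belong to $K_j$. Define the linear forms $L_j(t)=Qt+b_j$. For $w<p\leq z$, let
\[
\Omega_p'=\{t\in\Z/p\Z:\ L_j(t)\equiv0\ (\mathrm{mod}\ p)\text{ for some $j$ with }p\notin H_j\},
\]
and for $p\leq w$ let $\Omega_p'=\emptyset$. Write $r(p)=|\Omega_p'|$. For $w<p\leq z$, each form has exactly one root modulo $p$, so $r(p)\leq d(p)\leq\nu(p)$. Moreover, $r(p)=d(p)$ unless $p$ lies in
\[
\mathcal D=\{w<p\leq z:\ b_i\equiv b_j\ (\mathrm{mod}\ p)\text{ for some }i<j\}.
\]

Once the $b_j$ have been chosen, we select each $\Omega_p$ uniformly among the subsets of $\Z/p\Z$ of size $\nu(p)$ that contain $\Omega_p'$. These selections are made independently for the different primes $p\leq z$. We say that $n$ \emph{remains} if $n\bmod p\notin\Omega_p$ for all $p\leq z$.

\subsection{The probability of remaining}\label{survival}

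Fix $1\leq n\leq Y$, and let $E_n$ be the event that $L_j(n)\in\cB_{K_j}$ for all $j$. The values $L_j(n)$ are independent, and $L_j(n)$ is uniformly distributed over the integers of $I_n$ that belong to $K_j$. By Lemma \ref{window},
\begin{equation}\label{probE}
\mathbb P(E_n)\sim\prod_{j=1}^mg(\delta_j,u)\,\Pi_{K_j}(z),
\end{equation}
uniformly in $n$.

\begin{lemma}\label{completion}
For every choice of $b_1,\ldots,b_m$ for which $E_n$ holds, the conditional probability that $n$ remains is at least
\[
\frac{V_\nu(z)}{\prod_{j}\Pi_{K_j}(z)}\bigg(1-m\sum_{p\in\mathcal D}\frac1p\bigg).
\]
\end{lemma}

\begin{proof}
If $E_n$ holds, then no prime outside $K_j$ divides $L_j(n)$, so $n\bmod p\notin\Omega_p'$ for every $p\leq z$. The set $\Omega_p\setminus\Omega_p'$ consists of $\nu(p)-r(p)$ classes, chosen uniformly from the $p-r(p)$ available ones. The conditional probability is therefore exactly
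\[
\prod_{p\leq z}\frac{p-\nu(p)}{p-r(p)}=V_\nu(z)\prod_{w<p\leq z}\Big(1-\frac{r(p)}{p}\Big)^{-1}.
\]
In view of \eqref{prodPi}, we must bound from below the product over $w<p\leq z$ of the quantities
\[
\Big(1-\frac1p\Big)^{d(p)}\Big(1-\frac{r(p)}{p}\Big)^{-1}\geq\frac{p-d(p)}{p-r(p)}.
\]
The right-hand side equals $1$ if $p\notin\mathcal D$, and it is always at least $1-m/p>0$. Hence the product is at least $\prod_{p\in\mathcal D}(1-m/p)\geq1-m\sum_{p\in\mathcal D}1/p$.
\end{proof}

\begin{lemma}\label{coincidence}
For all large $Y$, uniformly in $n$, we have $\displaystyle\mathbb E\bigg(\sum_{p\in\mathcal D}\frac1p\ \bigg|\ E_n\bigg)\leq\frac{c_0m^2}{\sqrt w}$.
\end{lemma}

\begin{proof}
Conditionally on $E_n$, the values $L_j(n)$ are still independent, and $L_j(n)$ is uniformly distributed over $\cB_{K_j}\cap I_n$. The congruence $b_i\equiv b_j\pmod p$ is equivalent to $L_i(n)\equiv L_j(n)\pmod p$. Fixing $L_j(n)$ and applying Lemma \ref{spread} to $K_i$, we see that its conditional probability is at most $c_0/\sqrt p$ when $w<p\leq z$. So the expectation is at most
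\[
\binom m2\sum_{p>w}\frac{c_0}{p^{3/2}}\leq\binom m2\frac{2c_0}{\sqrt w}\leq\frac{c_0m^2}{\sqrt w}.\qedhere
\]
\end{proof}

\begin{proofbold}{Proposition \ref{key}}
By \eqref{probE} and Lemmas \ref{completion} and \ref{coincidence}, every integer $1\leq n\leq Y$ remains with probability at least
\[
\bigg(1-\frac{c_0m^3}{\sqrt w}+o(1)\bigg)\,V_\nu(z)\prod_{j=1}^mg(\delta_j,u),
\]
where the term $o(1)$ is uniform in $n$ for fixed $w$. Summing over $n$ gives a lower bound for the expected number of remaining integers. Some choice of the sets $\Omega_p$ does at least as well as the expectation, so
\[
\liminf\frac{S_\nu(y,z)}{y\,V_\nu(z)}\geq\bigg(1-\frac{c_0m^3}{\sqrt w}\bigg)\prod_{j=1}^mg(\delta_j,u).
\]
The left-hand side does not depend on $w$, and $c_0$ is absolute. Letting $w\to\infty$ completes the proof.
\end{proofbold}

\section{Main term and conclusion}\label{conclusion}

A \emph{$k$-cover} is a finite abelian group $A$ together with a nonempty list of proper subgroups $A_1,\ldots,A_m$ such that every element of $A$ lies outside at most $k$ of them. If $\delta_j$ is the density of $A_j$, the \emph{weight} of the cover is $\prod_jg(\delta_j,1)$. We define
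\begin{equation}\label{defC}
C_k=e^{-\gamma k}\,\sup\{\text{weights of $k$-covers}\}.
\end{equation}

The Weierstrass product for $\Gamma$ gives
\[
\gamma\delta+\log\Gamma(1+\delta)=\sum_{n\geq1}\Big(\frac\delta n-\log\Big(1+\frac\delta n\Big)\Big).
\]
This lies between $0$ and $\pi^2\delta^2/12$, so that
\begin{equation}\label{gamma}
\frac{e^\gamma}{u}\exp\Big(\delta\log u-\frac{\pi^2\delta^2}{12}\Big)\leq g(\delta,u)\leq\frac{e^\gamma}{u}\exp(\delta\log u).
\end{equation}

\begin{lemma}\label{covers}
The constants $C_k$ have the following properties.
\begin{enumerate}
\item[$\mathbf{a)}$] $C_k\leq(4/\pi)^k$ for all $k\geq 1$.
\item[$\mathbf{b)}$] $C_{k+k'}\geq C_kC_{k'}$ for all $k,k'\geq1$.
\item[$\mathbf{c)}$] $C_1=1$.
\item[$\mathbf{d)}$] If $\ell$ is a prime and $k$ is a power of $\ell$, possibly $k=1$, then $C_k\geq e^{-\gamma k}\,g(1/\ell,1)^{(\ell k-1)/(\ell-1)}$.
\end{enumerate}
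\end{lemma}

\begin{proof}
$\mathbf{a)}$ Averaging over the elements of $A$ shows that $\sum_j(1-\delta_j)\leq k$. We claim that $\Gamma(1+\delta_j)\geq(\pi/4)^{1-\delta_j}$. There is equality if $\delta_j=1/2$. Otherwise $\delta_j\leq1/3$, and the claim holds because $\min_{t>0}\Gamma(t)>0.88>(\pi/4)^{2/3}$. Thus $g(\delta_j,1)\leq(4e^\gamma/\pi)^{1-\delta_j}$, and the weight is at most $(4e^\gamma/\pi)^k$.

$\mathbf{b)}$ Take a $k$-cover $(A,A_i)$ and a $k'$-cover $(A',A_j')$. The subgroups $A_i\times A'$ and $A\times A_j'$ form a $(k+k')$-cover of $A\times A'$, whose weight is the product of the two weights.

$\mathbf{c)}$ In a $1$-cover with $m\geq2$, we would have $A=A_1\cup A_2$. This is impossible, as each of the two subgroups has at most $|A|/2$ elements and both contain the identity. So $m=1$, and the weight is $g(1/\ell,1)$ for some integer $\ell\geq2$. Every such $\ell$ occurs. By \eqref{gamma}, these weights are at most $e^\gamma$ and tend to $e^\gamma$ as $\ell\to\infty$.

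$\mathbf{d)}$ Write $k=\ell^{s-1}$ and take all the hyperplanes through the origin in $\mathbb F_\ell^{\,s}$. There are $(\ell^s-1)/(\ell-1)$ of them, each of density $1/\ell$. The origin lies in all of them, and any other vector lies outside exactly $\ell^{s-1}$ of them.
\end{proof}

The covers in part $\mathbf{d)}$ are the simplex codes of coding theory.

\begin{proofbold}{Theorem \ref{main}}
Take a $k$-cover $(A,A_j)$. The group $A$ is a quotient of some $G_q$. Indeed, write $A$ as a product of cyclic groups of orders $n_i$, and let $q$ be a product of distinct primes $q_i\equiv1\pmod{n_i}$. Let $H_j\subset G_q$ be the inverse image of $A_j$. It has the same density as $A_j$, and $d(p)\leq k$ for every $p\nmid q$.

Since $\nu_\cH(p)=k$ for all large $p$, Proposition \ref{key} applies with $\nu=\nu_\cH$, $z=y$ and $u=1$. By Mertens' theorem, $V_{\nu_\cH}(y)\sim e^{-\gamma k}\fS(\cH)/\log^ky$. Therefore
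\[
\liminf_{y\to\infty}\frac{\rho_\cH(y)\log^ky}{\fS(\cH)\,y}\geq e^{-\gamma k}\prod_jg(\delta_j,1).
\]
Taking the supremum over all $k$-covers gives the lower bound $C_k$.

It remains to estimate $C_k$. Put $\theta=1/g(1/2,1)=\frac12\sqrt\pi\,e^{-\gamma/2}=0.66405\ldots$. Lemma \ref{covers}~$\mathbf{d)}$ with $\ell=2$ gives
\begin{equation}\label{power2}
C_k\geq e^{-\gamma k}\,\theta^{1-2k}=\theta\Big(\frac4\pi\Big)^k\qquad\text{when $k$ is a power of $2$}.
\end{equation}
In particular, $C_2\geq8\pi^{-3/2}e^{-\gamma/2}>1$. By parts $\mathbf{b)}$ and $\mathbf{c)}$, it follows that $C_k\geq C_2^{\lfloor k/2\rfloor}>1$ for all $k\geq2$.

Any $k$ is a sum of at most $\log(k+1)/\log2$ distinct powers of $2$. Since $\theta>2^{-3/5}$, part $\mathbf{b)}$ and \eqref{power2} give $C_k\geq(k+1)^{-3/5}(4/\pi)^k$. The upper bound is part $\mathbf{a)}$.
\end{proofbold}

\begin{remark}
What Lemma \ref{covers}~$\mathbf{c)}$ uses is that $\nu(p)=1$ for each prime, and not merely on average. Take $q=4$ and $H_1=H_2=\{1\}$, and put $\nu(p)=2$ for $p\equiv3\pmod4$ and $\nu(p)=0$ otherwise. This sieve has dimension one, and Proposition \ref{key} gives
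\[
S_\nu(y,y)\geq\Big(\frac4\pi+o(1)\Big)e^\gamma\,y\,V_\nu(y).
\]
In this normalization, the primes give the constant $1$ and Selberg's sieve gives the constant $2$. So an argument that uses only the dimension of the sieve cannot prove the Brun--Titchmarsh inequality with a constant below $4/\pi$, even if it makes full use of the fact that an interval is being sifted.
\end{remark}

\section{On the Brun--Titchmarsh theorem}\label{application}

We first pass from sifted sets to prime tuples, following Hensley and Richards \cite{HeRi}.

\begin{proofbold}{Theorem \ref{BT}}
Fix an admissible set $\cH_0$ of $k$ integers. Choose sets $\Omega_p$, for $p\leq y$, that attain $\rho_{\cH_0}(y)$, and let $\mathcal A\subset[1,y]$ be the set of remaining integers. We have $1\leq|\Omega_p|\leq k$. By the Chinese remainder theorem, there are integers $h_j\in((j-1)P(y),\,jP(y)]$, for $1\leq j\leq k$, such that
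\[
\{-h_1,\ldots,-h_k\}\bmod p=\Omega_p\qquad\text{for all }p\leq y.
\]
Let $\cH=\{h_1,\ldots,h_k\}$. Then $\nu_\cH(p)=\nu_{\cH_0}(p)$ for $p\leq y$, and $\cH$ is admissible once $y\geq k$.

Suppose that $y$ is large and that $p>y$. Then $\nu_{\cH_0}(p)=k$, and $\nu_\cH(p)=k$ unless $p$ divides $\prod_{i<j}(h_j-h_i)$. This product is nonzero and its logarithm is $O_k(y)$, so it has $O_k(y/\log y)$ prime factors larger than $y$. Each of them changes the singular series by a factor $1+O_k(1/y)$. Hence $\fS(\cH)\sim\fS(\cH_0)$, and Theorem \ref{main} gives
\[
|\mathcal A|\geq(C_k-\varepsilon)\,\fS(\cH)\frac{y}{\log^ky}
\]
for large $y$.

No element of $\mathcal A+\cH$ is divisible by a prime $p\leq y$. The first assertion follows on taking $x$ to be any multiple of $P(y)$ and $n=x+a$ with $a\in\mathcal A$.

By \eqref{selberg}, we have $|\mathcal A+\cH|\leq k|\mathcal A|\leq y$ for large $y$. So $\mathcal A+\cH$ also misses a class modulo every prime $p>y$, and it is admissible. Under the prime tuples conjecture, there are infinitely many $x$ such that $x+a+h$ is prime for all $a\in\mathcal A$ and $h\in\cH$. This proves the second assertion.
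\end{proofbold}

For the primes themselves we use Maier's matrix method. Its analytic input comes from a theorem of Gallagher, and we need the following consequence of the lemmas in \cite{Maier}.

\begin{lemma}[Gallagher, Maier]\label{gallagher}
For every $\varepsilon>0$, there are an integer $D\geq2$ and arbitrarily large values of $z$ such that, with $P=P(z)$ and $X=P^D$,
\[
\pi(2X;P,a)-\pi(X;P,a)\geq(1-\varepsilon)\frac{X}{\varphi(P)\log X}\qquad\text{whenever }(a,P)=1.
\]
\end{lemma}

\begin{proofbold}{Theorem \ref{maier}}
Fix $\ell\geq2$ and $\varepsilon>0$. Let $z\to\infty$ through the values given by Lemma \ref{gallagher}, and put $y=\log^uX$. Since $\log X\sim Dz$, we have $\log y/\log z\to u$, and $z\leq y<P$ for large $z$.

Apply Proposition \ref{key} with $\nu\equiv1$ and a single subgroup, of index $\ell$ in $G_q$, where $q\equiv1\pmod\ell$ is a prime. By the Chinese remainder theorem, we obtain an integer $x_0$ such that the set $\mathcal A=\{1\leq n\leq y:\ (x_0+n,P)=1\}$ satisfies
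\[
|\mathcal A|\geq\big(g(1/\ell,u)+o(1)\big)\,y\,\frac{\varphi(P)}{P}.
\]
Let $x$ run over the $X/P$ integers of $(X,2X]$ that are congruent to $x_0$ modulo $P$. For each $n\in\mathcal A$, the numbers $x+n$ include all but at most one of the integers of $(X,2X]$ in the reduced class $x_0+n$. By Lemma \ref{gallagher}, the mean of $\pi(x+y)-\pi(x)$ over these $x$ is at least
\[
\frac PX\,|\mathcal A|\bigg((1-\varepsilon)\frac{X}{\varphi(P)\log X}-1\bigg)\geq\big((1-\varepsilon)\,g(1/\ell,u)+o(1)\big)\log^{u-1}X.
\]
Some $x$ attains the mean, and for this $x$ we have $y\leq\log^ux$ and $\log x\sim\log X$. Letting $\varepsilon\to0$ shows that the upper limit is at least $g(1/\ell,u)$.

By \eqref{gamma}, we have $g(1/\ell,u)>e^\gamma/u$ as soon as $\ell>\pi^2/(12\log u)$. Finally, $g(1/2,2)=\sqrt{2e^\gamma/\pi}$.
\end{proofbold}

\section{Computational matters}

No computer search is involved. All the numerical values follow from $e^\gamma=1.781072\ldots$, $\Gamma(3/2)=\sqrt\pi/2$ and $\Gamma(4/3)=0.892979\ldots$, which give
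\[
g(1/2,1)=1.5058\ldots,\qquad g(1/3,1)=1.6454\ldots.
\]
The table lists the lower bounds furnished by Lemma \ref{covers}~$\mathbf{d)}$, rounded down, next to the constant in Selberg's bound \eqref{selberg}.

\begin{center}
\begin{tabular}{||c|c|c|c|c||}
\hline
$k$ & group & number of subgroups & $C_k\geq$ & $2^kk!$\\ \hline
$2$ & $\mathbb F_2^{\,2}$ & $3$ & $1.076$ & $8$\\ \hline
$3$ & $\mathbb F_3^{\,2}$ & $4$ & $1.297$ & $48$\\ \hline
$4$ & $\mathbb F_2^{\,3}$ & $7$ & $1.745$ & $384$\\ \hline
$8$ & $\mathbb F_2^{\,4}$ & $15$ & $4.586$ & $10321920$\\ \hline
\end{tabular}
\end{center}

By Lemma \ref{covers}~$\mathbf{a)}$, no other choice of subgroups can improve the growth rate $4/\pi$.

\end{document}
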